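\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb,mathrsfs,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\pH}{{}^{\mathrm p}\!H}
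\newcommand{\Kn}{K^{\natural}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Cores}{Cores}

\begin{document}
\title[Pencils with arbitrary degenerate fibres]{Rational points on pencils with arbitrary\\ degenerate fibres over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a global function field of odd characteristic. We prove that
rational points are dense in the Brauer--Manin set of every conic bundle
surface over $k$, provided that the constant field is large in terms of the
number of degenerate fibres and the gonality of $k$. More generally, we
establish the fibration method for rational points over such fields, with
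non-split fibres of any degree and with non-abelian splitting fields. The proof
uses prime values of binary forms, which we obtain from a vanishing theorem in
\'etale cohomology.
\end{abstract}
\maketitle

\section{Introduction}

A conic bundle surface over a global field $k$ is a smooth projective surface
$X$ with a morphism to $\PP^1_k$ whose fibres are plane conics. A conjecture of
Colliot-Th\'el\`ene and Sansuc \cite{CTS79} predicts that $X(k)$ is dense in
the Brauer--Manin set $X(\A)^{\Br}$. Over number fields this follows from
Schinzel's hypothesis \cite{CTS82,CTSD}. Behind this lies the more general
question of whether density in the Brauer--Manin set passes from the fibres of
a pencil to its total space. Harpaz and Wittenberg \cite{HW} reduced that
question to a conjecture on locally split values of polynomials; see also
\cite{HWW}.

What is known unconditionally depends on the degenerate fibres. Let $r$ be
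their number over $\bar k$. The conjecture holds over number fields for
$r\leq 5$, by \cite{CTSSD,CT,Sal,SS}. Browning, Matthiesen and Skorobogatov
\cite{BMS} allowed $r$ to be arbitrary, for $k=\QQ$, when every degenerate
fibre lies over a rational point. Their theorem was extended to other pencils
in \cite{HSW,HW}, and Achenjang and Woo \cite{AW} have added one fibre over an
imaginary quadratic point. A degenerate fibre over a point of large degree
leads to prime values of a binary form of large degree, and none of these
methods applies.

The same difficulty is present over function fields. Tian \cite{Tian} has
proved the local-global principle for zero-cycles on geometrically rational
surfaces there, but this does not yield rational points on conic bundles.
Schinzel's hypothesis is known over $\FF_q[T]$ when the degree of the argument
is fixed and $q\to\infty$, as in \cite{Entin}, whereas weak approximation
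requires that $q$ be fixed and the degree grow. In the latter regime Sawin and
Shusterman \cite{SSh1,SSh2} have treated twin primes and quadratic polynomials,
for $q$ a large power of the characteristic.

In this article we remove the restriction on the degenerate fibres over
function fields with a large constant field. Throughout, $k$ is a global
function field of characteristic $p$ with constant field $\FF_q$. We fix
$T\in k$ such that $k/\FF_q(T)$ is finite and separable, of degree $\gamma$.
One may take $\gamma$ to be the gonality of $k$.

\begin{theorem}\label{t:conic}
There is a constant $q_1(r,\gamma)$ with the following property. If
$q\geq q_1(r,\gamma)$ is odd and $X$ is a conic bundle surface over $k$ with at
most $r$ degenerate geometric fibres, then $X(k)$ is dense in $X(\A)^{\Br}$.
\end{theorem}

The bound on $q$ is independent of the coefficients of $X$, of its places of
bad reduction and of the approximation required, and $q$ may be prime. Thus one
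absolute constant serves for all del Pezzo surfaces over $\FF_q(T)$ with a
conic bundle structure, including those of degree $1$ and $2$, since these have
$r\leq7$. The theorem also covers $y^2-az^2=P(t)$ for separable $P$ of any
degree. We do not treat small constant fields, and our method gives nothing
over number fields.

\medskip

Theorem \ref{t:conic} is deduced from a statement about primes. For
$1\leq i\leq s$, let $L_i/K_i/k$ be finite separable field extensions, with
$K_i=k(\theta_i)$. Assume that the $\theta_i$ have distinct minimal
polynomials, and put
$$
d=\sum_i[K_i:k],\qquad \Delta=\sum_i[L_i:\FF_q(T)].
$$
We suppose that $d\geq2$, which can be arranged by adding fields
$L_i=K_i=k$. Let $\Gamma_i$ be the Galois group of the largest abelian
subextension of $L_i/K_i$, written additively, and let
$\rec_w:K_{i,w}^*\to\Gamma_i$ be the local reciprocity maps. Let $S_0$ consist
of the poles of $T$, the places of $k$ above a place of $\FF_q(T)$ that
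ramifies in some $L_i$, and the places at which the product of the minimal
polynomials of the $\theta_i$ fails to be integral with unit discriminant. For
$x=(x_1,x_2)$ write $e_i(x)=x_1-\theta_ix_2$.

\begin{theorem}\label{t:primes}
There is a constant $q_0(\Delta)$ such that the following holds for
$q\geq q_0(\Delta)$. Let $S\supset S_0$ be a finite set of places. For $v\in S$
let $x_v\in k_v^2$ be such that each $e_i(x_v)$ is invertible in
$K_i\otimes k_v$, and assume that
\begin{equation}\label{eq:rec}
\sum_{v\in S}\sum_{w\mid v}\rec_w(e_i(x_v))=0,\qquad i=1,\ldots,s.
\end{equation}
Then there is $x\in\OO_S^2$, whose image in $\PP^1(k_v)$ is arbitrarily close
to that of $x_v$ for $v\in S$, such that each $e_i(x)$ generates a prime ideal
of the $S$-integers of $K_i$ lying below a prime of $L_i$ of residual degree
one.
\end{theorem}

When $L_i=K_i$ this is a homogeneous Schinzel hypothesis. The splitting
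condition is what allows us to go beyond pencils whose fibres split over
abelian extensions, to which the classical use of Schinzel's hypothesis is
confined. We obtain the following counterpart of
\cite[Thm.~9.17]{HW}, which over number fields is conditional.

Let $f:X\to\PP^1_k$ be a smooth surjective morphism, with $X$ geometrically
integral and not necessarily proper. Let $U\subset\PP^1_k$ be an open set
containing $\infty$, over which the fibres are geometrically integral. Suppose
that its complement consists of separable closed points $m_i$, given by
$t=\theta_i$, of total degree at least $2$. Let $B\subset\Br(f^{-1}(U))$ be a
finite subgroup of order prime to $p$. Choose an irreducible component $Y_i$ of
$X_{m_i}$. The residues of $B$ define a connected abelian \'etale cover
$Y_i'\to Y_i$. Let $L_i$ be the algebraic closure of $K_i=k(m_i)$ in
$k(Y_i')$, and define $\Delta$ as above.

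\begin{theorem}\label{t:fib}
Assume that $q\geq q_0(\Delta)$. Let $(P_v)\in X(\A)^{\Br}$ and let $S$ be a
finite set of places. Then there exist $t\in U(k)$ and an adelic point of
$X_t$ which is orthogonal to $B$ and arbitrarily close to $P_v$ for $v\in S$.
\end{theorem}

We record the case $B=0$ for projective varieties. In the next statement
$\Delta$ is formed from the smooth locus of $f$.

\begin{theorem}\label{t:proj}
Let $X$ be smooth, projective and geometrically integral, and let
$f:X\to\PP^1_k$ have smooth geometrically integral generic fibre. Assume that
all fibres are geometrically reduced, that those which are not geometrically
integral lie over separable points, and that all but finitely many fibres over
$\PP^1(k)$ satisfy the Hasse principle and weak approximation. If
$q\geq q_0(\Delta)$, then $X(k)$ is dense in $X(\A)^{\Br}$.
\end{theorem}

\medskip

The main work is in \S\ref{s:van}. The values $(e_i(x))_i$ fill a linear
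subspace $V$ of a space $\EE$ of functions on a curve, and the arithmetic
functions that concern us are traces of sheaves $K$ on $\EE$. The weak
Lefschetz theorem computes the cohomology of $\PP(V)$ in high degrees, but with
coefficients in the exceptional inverse image of $K$, which differs from the
restriction of $K$ on a set of bounded codimension. We show that this set is
swept out by smaller instances of the original problem, and that the loss of
dimension outweighs the cost of an induction. Theorem \ref{t:primes} is proved
in \S\ref{s:primes} and the other results in \S\ref{s:fib}.

The use of sheaves on symmetric powers to study factorisation, with
cancellation coming from vanishing of cohomology, is due to Hast and Matei
\cite{HM} and Sawin \cite{Saw1,Saw2}. Lefschetz arguments governed by a
singular locus go back to Katz \cite{Katz}. The passage from a linear range of
vanishing to an asymptotic formula for large fixed $q$ is that of Ellenberg,
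Venkatesh and Westerland \cite{EVW}. In \S\ref{s:fib} we adapt the arguments of
\cite{Har,CTSD,HW}.

\section{Vanishing of cohomology}\label{s:van}

In this section varieties are over $\kappa=\bar\FF_p$, sheaves are
constructible $\bar\QQ_\ell$-sheaves with $\ell\neq p$, and Tate twists are
ignored. We use the formalism of perverse sheaves from \cite{BBD}.

Let $\pi:D\to C$ be a finite generically \'etale morphism of degree $d\geq2$
between smooth projective curves, with $C$ connected. Let $\theta$ generate the
ring of rational functions on $D$ over $\kappa(C)$, and put
$e(x)=x_1-\theta x_2$ for $x\in\kappa(C)^2$. The map $e$ is injective.

Fix a finite set of \emph{colours}. These are pairwise non-isomorphic pairs
$(\F_\alpha,\epsilon_\alpha)$, where $\epsilon_\alpha$ is a sign and
$\F_\alpha$ is an irreducible local system with finite monodromy on a dense
open subset of a component of $D$. Let $r_0$ be their number. Choose a
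connected Galois cover $\tilde D\to C$ which dominates every component of $D$
and trivialises every $\F_\alpha$. A point $v\in C$ is \emph{good} if
$\tilde D$ is \'etale above $v$ and $\theta$ takes $d$ distinct finite values
above $v$.

Let $U\subset D$ be the inverse image of a dense affine open set of good
points. A \emph{pattern} is a vector $\n=(n_\alpha)$ of non-negative integers.
Put $N=\sum n_\alpha$. Push $\F_\alpha^{\boxtimes n_\alpha}$ forward to
$\Sym^{n_\alpha}U$, and take the part on which the symmetric group acts
trivially if $\epsilon_\alpha=+$, or by the sign if $\epsilon_\alpha=-$. Let
$K_\n$ be the direct image of the external product of these sheaves under the
addition map to $\Sym^NU$, extended by zero to $\Sym^ND$. It is lisse on the
reduced divisors in $U$. On pairs of disjoint divisors we have an isomorphism
of sheaves
\begin{equation}\label{eq:fact}
K_\n(E+E')=\bigoplus_{\n'+\n''=\n}K_{\n'}(E)\otimes K_{\n''}(E').
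\end{equation}
On each component of $D$ discard one colour of rank one and sign $+$ for which
$n_\alpha$ is largest, if there is such a colour. Let $J(\n)$ be the sum of the
remaining $n_\alpha$. In \eqref{eq:fact} we have $J(\n'')\geq J(\n)-\deg E$.

\begin{lemma}\label{l:AJ}
Suppose that $D$ is connected, and let $\mathfrak M$ be an effective divisor
with support $D\setminus U$. If $\Phi$ is a fibre of the Abel--Jacobi map
$a:\Sym^NU\to\Pic^N_{\mathfrak M}(D)$, then $H^i_c(\Phi,K_\n)=0$ for
$i>2N-J(\n)+r_0$.
\end{lemma}

\begin{proof}
Fix $y_0\in U$ and use it to identify $\Pic^N_{\mathfrak M}$ with the
generalised Jacobian $G$. Let $g=\dim G$ and define $\sigma:G\times U\to G$ by
$\sigma(z,y)=z+[y-y_0]$. For a complex $A$ on $G$ and an irreducible local
system $\F$ on $U$, put $A*\F=R\sigma_!(A\boxtimes\F[1])$. This operation
raises perverse degree by at most $1$. Call a simple perverse sheaf
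\emph{special} if it is $\mathscr P[g]$, with $\mathscr P$ lisse on $G$ and
$\sigma^*\mathscr P\cong\mathscr P\boxtimes\chi$ for some $\chi$ of rank one.

If $P$ is special then $P*\F=P\otimes R\Gamma_c(U,\F\otimes\chi^{-1})[1]$. Now
let $P$ be any simple perverse sheaf, and suppose that $P'=\pH^1(P*\F)$ is
non-zero. By \cite[4.2.6]{BBD}, $\sigma^*P'[1]$ is a quotient of the simple
perverse sheaf $P\boxtimes\F[1]$. Hence the two are isomorphic and $P'$ is
simple. Restricting to $G\times\{y\}$, we see that $\F$ has rank one, that
$P\cong P'$, and that $P$ is isomorphic to its translate by $[y-y_0]$. These
elements generate $G(\kappa)$, so $P$ is lisse, and $P'$ is special.

The complex $A=Ra_!K_\n[N]$ is a direct summand of one obtained from the
skyscraper at the origin by $N$ operations $*\F$. By induction, every
constituent of $\pH^i(A)$ with $i>0$ is special. Suppose that the top perverse
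degree $i_0$ of $A$ is positive, and let $\mathscr P[g]$ be a simple quotient
of $\pH^{i_0}(A)$. Then $H_c^{i_0+g}(G,A\otimes\mathscr P^\vee)$ surjects onto
$H_c^{2g}(G,\mathscr P\otimes\mathscr P^\vee)\neq0$. The inverse image of
$\mathscr P$ on $U^N$ is a sum of copies of $\chi^{\boxtimes N}$. Since
$\pi_1(U^N)\to\pi_1(\Sym^NU)$ is surjective, $a^*\mathscr P$ is a sum of copies
of the symmetric power $\chi^{(N)}$. Thus $K_\n\otimes(\chi^{(N)})^{-1}$ has
compactly supported cohomology in degree $N+i_0+g$.

By the K\"unneth formula that cohomology is the tensor product over $\alpha$ of
the invariant or sign part of
$H^*_c(U,\F_\alpha\otimes\chi^{-1})^{\otimes n_\alpha}$. Here $H^0_c=0$, while
$H^2_c$ is one-dimensional if $\F_\alpha\cong\chi$ and zero otherwise. So the
factor indexed by $\alpha$ lies in degrees at most $n_\alpha+1$, unless it
belongs to the colour $(\chi,+)$, when the bound is $2n_\alpha$. Hence
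$N+i_0\leq2N-J(\n)+r_0$. The stalks of $A$ lie in degrees at most
$\max(i_0,0)$, and $J(\n)\leq N$, so the lemma follows.
\end{proof}

We next describe a class of linear systems that is stable under our induction.
For $v\in C$ write $\OO_v$ for the local ring, $\m_v$ for its maximal ideal,
and $\bar\OO_v=(\pi_*\OO_D)_v$. Let $c_0$ be a large constant depending on
$\tilde D$, to be specified in the proof of Lemma \ref{l:nat}.

\begin{definition}
A \emph{box} consists of the following data.
\begin{enumerate}
\item A non-empty finite set $S\subset C$ containing all bad points, and
integers $c_v\geq2$ for $v\in S$, with $c_v\geq c_0$ if $v$ is bad. We put
$R_v=\OO_v+\m_v^{c_v}\bar\OO_v$, a local ring with residue field $\kappa$.
\item An $\OO_C$-lattice $\E$ of rational functions on $D$, with
$\E_v=\bar\OO_v$ for $v\notin S$ and $\E_v=\eta_vR_v$ for $v\in S$.
\item An $\OO_C$-lattice $\V\subset\kappa(C)^2$, with $\V_v=\OO_v^2$ for
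$v\notin S$, such that $e(\V)\subset\E$ and
$e(\V_v)\not\subset\eta_v\rad R_v$ for $v\in S$.
\end{enumerate}
Its \emph{depth} is $M=\sum c_v$. Its \emph{width} $W$ is the largest integer
such that $H^1(\V(-Z))$ and $H^1(\E(-Z))$ vanish for all effective divisors
$Z$ of degree at most $W$.
\end{definition}

Put $V=H^0(\V)$ and $\EE=H^0(\E)$, and regard $V$ as a subspace of $\EE$
through $e$. Both spaces surject onto the sections over any divisor of degree
at most $W$. Let $\LL$ be the line bundle on $D$ generated by $\E$, and let
$\dv f$ be the divisor of $f\in\EE$ as a section of $\LL$. For $v\in S$,
reduction modulo $\eta_v\rad R_v$ gives a linear form $\lambda_v$ on $\EE$. It
is non-zero at $f$ exactly when $f$ has no zero above $v$. Let $\EE^\circ$ and
$V^\circ$ be the open sets on which no $\lambda_v$ vanishes, and take
$U=D\setminus\pi^{-1}(S)$. Given a pattern $\n$ with $N=\deg\LL$, let $K$ be
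the sheaf $K_\n(\dv f)$ on $\EE^\circ$, extended by zero to $\EE$.

For $x\in V$, let $E(x)$ be the part of $\dv e(x)$ lying above those $v$ which
either belong to $S$ or lie below a multiple point of $\dv e(x)$. Put
$m(x)=\deg E(x)$, with $m(x)=\infty$ if $e(x)$ vanishes on a component of $D$.
Let $V^\flat\subset V^\circ$ be the open set where $m(x)=0$. Finally, let
$g_D$ be the sum of the genera of the components of $D$, and put
$$
\Theta=\min\{W,\ J(\n)-(2d+2)M-2g_D-r_0\},\qquad
\delta=\frac1{4d(2d+3)}.
$$

\begin{theorem}\label{t:van}
For every box and every pattern, the groups $H^i_c(V^\flat,K)$ and
$H^i_c(V^\circ,K)$ vanish for $i>2\dim V+1-\delta\Theta$.
\end{theorem}

This is trivial if $\delta\Theta\leq1$, so in the next three lemmas we may
assume that $W>56$.

\begin{lemma}\label{l:codim}
For real $0<m\leq W$, the set $\{x\in V:m(x)\geq m\}$ has codimension at least
$m/(2d)$.
\end{lemma}

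\begin{proof}
Let $P\in D$ lie above $v$ with ramification index $\varepsilon_P$. The
condition
\begin{equation}\label{eq:cond}
\ord_P\dv e(x)>(j-1)\varepsilon_P
\end{equation}
cuts out a subspace of codimension at least $j$ in $\V_v/\m_v^j\V_v$. Indeed,
there is $x'\in\V_v$ such that $e(x')$ generates $\LL$ at $P$, and the subspace
meets the image of $\OO_vx'$ trivially. Suppose that $m(x)\geq m$. For $v$
below $E(x)$, let $j_v$ be the largest $j$ for which \eqref{eq:cond} holds at
some $P$ above $v$. Then $\sum j_v\geq m/d$, and $j_v\geq2$ for $v\notin S$. By
omitting some $v$ and decreasing one $j_v$, we can arrange that
$m/d\leq\sum j_v\leq m/d+2\leq W$, still with $j_v\geq2$ for $v\notin S$. The
same can be done with a single $v\in S$ if $m(x)=\infty$. The conditions are
then independent on $V$. Each point outside $S$ accounts for one parameter, so
the codimension is at least $\frac12\sum j_v$.
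\end{proof}

Let $\iota:V\to\EE$ be the inclusion, let $c$ be its codimension, and define
$$
\Kn=R\iota^!K[2c].
$$
To study this complex locally, let
$\EE_m\subset\Sym^mD\times\EE$ be the scheme of pairs $(E,f)$ with $f|_E=0$,
and let $V_m$ be the inverse image of $V$. Consider the open part of $\EE_m$ on
which $f$ is non-zero on every component and $\dv f-E$ is reduced, contained in
$U$ and disjoint from $E$. It is \'etale over $\EE$, and on it
\begin{equation}\label{eq:loc}
K=\bigoplus_{\n'+\n''=\n}K_{\n'}(E)\otimes K_{\n''}(\dv f-E),
\end{equation}
where the second factors are lisse.

\begin{lemma}\label{l:nat}
\begin{enumerate}
\item[(a)] $H^i_c(V\setminus0,\Kn)=0$ for $i>2\dim V-\Theta$.
\item[(b)] The support of $\HH^i(\Kn)$ has codimension at least $i$ in $V$.
\item[(c)] $\Kn=K$ on $V^\flat$, and $\Kn$ is concentrated in degree $0$
outside a set of codimension at least $2$.
\end{enumerate}
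\end{lemma}

\begin{proof}
(a) Put $\mathfrak M=\sum c_v\pi^*v$. Reducing $f/\eta_v$ modulo $\mathfrak M$
maps $\EE^\circ$ to $\prod_v(\OO_v/\m_v^{c_v})^*$, which has dimension $M$. Each
fibre is a product, over the components of $D$, of fibres of Abel--Jacobi maps.
By Lemma \ref{l:AJ}, $H^i_c(\EE^\circ,K)=0$ for $i>2M+2N-J(\n)+r_0$. The
Riemann--Roch theorem for $\LL(-\mathfrak M)$ gives $\dim\EE\geq N-dM-g_D$.
Hence this group vanishes for $i>2\dim\EE-\Theta$.

Away from the origin $K$ and $\Kn$ descend to $\PP(\EE)$ and $\PP(V)$. Pulling
back along a $\mathbb G_m$-torsor raises the top non-zero degree of compactly
supported cohomology by exactly $2$, so we may work projectively. There is an
exact sequence
$$
H^{i+2c-1}(\PP(\EE)\setminus\PP(V),K)\to H^i(\PP(V),\Kn)\to
H^{i+2c}(\PP(\EE),K).
$$
The last group vanishes for $i>2\dim\PP(V)-\Theta$. The complement of $\PP(V)$
is a union of $c$ affine open sets, so by Artin's theorem it has cohomological
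dimension at most $\dim\PP(\EE)+c-1$. Thus the first group vanishes for
$i>\dim\PP(V)$. Since $\dim\PP(V)\geq W\geq\Theta$, this proves (a).

(b) The sheaf $K$ lies in perverse degrees at most $\dim\EE$, and $R\iota^!$
raises perverse degree by at most $c$. So $\Kn$ lies in perverse degrees at
most $\dim V$, which is the assertion.

(c) Suppose that, \'etale locally at $x$, the sheaf $K$ is a sum of lisse
sheaves tensored with sheaves pulled back by a smooth morphism whose
restriction to $V$ is also smooth. Then $\Kn\cong K$ near $x$, by smooth base
change and purity. This applies on $V^\flat$.

Within $V^\circ$, a triple point of $\dv e(x)$, or two double points over
different points of $C$, occur in codimension at least $2$. Two double points
over the same $v$ force $x\in\m_v^2\V_v$, which occurs in codimension at least
$3$. If the only multiple point is a double point $P$, then $V$ surjects onto
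$H^0(2P,\LL)$. Hence $\EE_2$ and $V_2$ are smooth over $\Sym^2D$ near $(2P,x)$,
and \eqref{eq:loc} has the required form.

It remains to consider a general point $x$ of the hyperplane $\lambda_v=0$ in
$V$. Let $t$ be a uniformiser at $v$. For $f\in\EE$ write
$$
f/\eta_v=\alpha_f(t)+t^{c_v}\beta_f,
$$
where $\alpha_f$ is a polynomial of degree less than $c_v$ and
$\beta_f\in\bar\OO_v$, both linear in $f$. As $x$ is general,
$\alpha_{e(x)}$ has a simple zero at $0$ and $E(x)=\pi^*v$. On an \'etale
neighbourhood of $x$ in $\EE$, let $b(f)\in C$ be the point near $v$ at which
$\alpha_f(t)=0$, and let $E_f$ be the part of $\dv f$ near $\pi^*v$. The map
$b$ is smooth, as is its restriction to $V$. By \eqref{eq:loc} it suffices to
show that $K_{\n'}(E_f)\cong K_{\n'}(\pi^*b(f))$ locally.

Let $\Lambda$ be the completed local ring of $\EE$ at $x$. Let $P\in D$ lie
above $v$, let $y$ be a uniformiser at a point of $\tilde D$ above $P$, and let
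$H$ be the stabiliser of this point in the Galois group over $D$. Write
$t=\phi(y)$. We choose $c_0$ so that $y^2\phi'(y)^2$ divides $t^{c_0}$ at each
of the finitely many points above bad $v$. For good $v$ it divides $t^2$. By
Hensel's lemma there is a unique $t'\in t+t^{c_v}\Lambda[[y]]$ with
$\alpha_f(t')=f/\eta_v$. Again by Hensel's lemma there is a unique
$\Lambda$-automorphism $\psi$ of $\Lambda[[y]]$ which sends $t$ to $t'$ and is
the identity modulo $y^2\phi'(y)$. This ideal is stable under $H$, and $H$
fixes $t$ and $t'$, so $\psi$ commutes with $H$. Thus the inverse images in
$\tilde D$ of $E_f$ and of $\pi^*b(f)$ are equivariantly isomorphic over
$\Lambda$. By Artin approximation the same is true \'etale locally. Both
sheaves vanish where $b=v$. Elsewhere they are determined by these \'etale
covers with their group actions, so they are isomorphic.
\end{proof}

Now fix $x_0\in V$ with $1\leq m=m(x_0)\leq W/3$, and write
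$Z=\pi_*E(x_0)=\sum m_vv$. We form a new box by adjoining the support of $Z$ to
$S$, with $c_v=2$ at the new points, and setting
$$
\V'_v=\OO_vx_0+\m_v^{m_v+2}\V_v,\qquad \E'_v=e(x_0)R_v\qquad(m_v>0).
$$
The other data are unchanged. To see that this is a box, recall that an element
of a finite $\OO_v$-algebra divides its norm in that algebra. This gives
$\m_v^{m_v}\E_v\subset e(x_0)R_v$ for $v\in S$, and
$\m_v^{m_v}\E_v\subset e(x_0)\bar\OO_v$ for $v\notin S$. In either case
$\m_v^{m_v+2}\E_v\subset e(x_0)\rad R_v$. The new points have $m_v\geq2$, so
the new width and depth satisfy
\begin{equation}\label{eq:cost}
W'\geq W-3m,\qquad M'\leq M+m.
\end{equation}
The same inclusion shows that $V'^\flat$ consists of those $x\in V$ with
$\pi_*E(x)=Z$ which lie in $\OO_v^*x_0+\m_v^{m_v+2}\V_v$ whenever $m_v>0$. We
call $V'^\flat$ the \emph{class} of $x_0$. On it $E(x)=E(x_0)$, and so
$\dim V'<\dim V$ by Lemma \ref{l:codim}.

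\begin{lemma}\label{l:class}
On $V'^\flat$, each cohomology sheaf of $\Kn$, and also $K$, is a direct sum of
sheaves attached to the new box and to patterns $\n''$ with
$J(\n'')\geq J(\n)-m$.
\end{lemma}

\begin{proof}
For $K$ this follows from \eqref{eq:loc}. Over $\Sym^mD$ consider the vector
bundles with fibres $H^0(\pi_*E,\V)$ and $H^0(\pi_*E,\E)$. Since
$E\leq\pi^*\pi_*E$, vanishing on $E$ defines closed subschemes $\bar V_m$ and
$\bar\EE_m$ of their total spaces. As $m\leq W$, the two bundles are quotients
of the trivial bundles with fibres $V$ and $\EE$. We therefore have a
commutative square
$$
\begin{array}{ccc}
V_m&\longrightarrow&\EE_m\\
\downarrow&&\downarrow\\
\bar V_m&\stackrel{\bar e}{\longrightarrow}&\bar\EE_m
\end{array}
$$
with smooth vertical arrows. By \eqref{eq:loc}, on the \'etale open set
considered there, $\Kn$ is the sum of the tensor products of the lisse sheaves
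$K_{\n''}(\dv e(x)-E)$ with the inverse images of shifts of the complexes
$A_{\n'}=R\bar e^{\,!}K_{\n'}(E)$ on $\bar V_m$.

The units of $H^0(\pi_*E,\OO_C)$ form a smooth group scheme over $\Sym^mD$,
which acts on $\bar V_m$ and $\bar\EE_m$ compatibly with $\bar e$. By smooth
base change $A_{\n'}$ is equivariant. The map $x\mapsto(E(x_0),x)$ sends
$V'^\flat$ into a single orbit. The orbit map is the restriction of a linear
surjection to an open set, so it is smooth with connected fibres. Hence the
cohomology sheaves of $A_{\n'}$ are constant on the orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:van}]
We use induction on $\dim V$, and may assume that $\delta\Theta>1$. Let $A$ be
either $\Kn$ or $K$. Let $\tau(x)$ be the top degree of the stalk $A_x$, and
for locally closed $Y\subset V$ put
$$
b(Y)=\max_i\big(2\dim\{x\in Y:\tau(x)=i\}+i\big).
$$
Say that $Y$ \emph{saves} $h$ if $H^j_c(Y,A)=0$ for $j>b(Y)-h$. Every $Y$ saves
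$0$. If all fibres of a morphism $Y\to Y_1$ save $h$, then so does $Y$. To see
this, stratify $Y_1$ so that the fibre dimensions of the sets $\{\tau=i\}$ are
constant on each stratum, and apply the Leray spectral sequence.

Let $1\leq m\leq W/3$ and $Y_m=\{x:m(x)=m\}$. By Lemma \ref{l:class}, $\tau$ is
constant on each class in $Y_m$. By that lemma, \eqref{eq:cost} and the
inductive hypothesis, each class saves
$$
h_m=\delta\big(\Theta-(2d+3)m\big)-1=\delta\Theta-\frac m{4d}-1.
$$
We claim that $Y_m$ saves $h_m$. Consider the pairs $(Z,x)\in\Sym^mC\times V$
such that the norm of $e(x)$ vanishes on $Z$, and each point of $Z$ lies in $S$
or below a multiple zero of $e(x)$. They form a closed set, which is proper
over $V$ with image $\{m(x)\geq m\}$. Over $Y_m$ the projection is bijective,
hence a universal homeomorphism. We may therefore regard $x\mapsto\pi_*E(x)$ as
a morphism on $Y_m$. Its fibre over $\sum m_vv$ maps to
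$\bigoplus_v\V_v/\m_v^{m_v+2}\V_v$, and the classes are the inverse images of
the orbits of $\prod_v(\OO_v/\m_v^{m_v+2})^*$. By Rosenlicht's theorem this
space has an invariant stratification with geometric quotients. The claim
follows.

The set $Y_m\cap\{\tau=i\}$ has codimension $n\geq\max(1,i,m/2d)$, by Lemmas
\ref{l:codim} and \ref{l:nat}(b). The case $n=i=1$ is excluded by Lemma
\ref{l:nat}(c). Hence $2n-i\geq\max(2,m/2d)\geq1+m/(4d)$, and
$$
b(Y_m)-h_m\leq2\dim V-\delta\Theta.
$$
In the same way the set $\{x\neq0:m(x)>W/3\}$ has
$b\leq2\dim V-W/(6d)\leq2\dim V-\delta\Theta$. So the complement $Y$ of
$V^\flat$ in $V\setminus0$ satisfies $H^j_c(Y,A)=0$ for
$j>2\dim V-\delta\Theta$. Taking $A=\Kn$, the exact sequence
$$
H^{i-1}_c(Y,\Kn)\to H^i_c(V^\flat,K)\to H^i_c(V\setminus0,\Kn)
$$
and Lemma \ref{l:nat}(a) prove the assertion for $V^\flat$. Taking $A=K$ then
gives the assertion for $V^\circ$.
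\end{proof}

\section{Prime values}\label{s:primes}

We now prove Theorem \ref{t:primes}. Let $C$ be the curve of $k$, and let $D$
and $D'$ be the disjoint unions of the curves of the $K_i$ and of the $L_i$.
Let $\nu:D'\to D$ be the natural map, and let $U$ and $U'$ be the parts of $D$
and $D'$ lying outside $S$. Put $\theta=(\theta_i)$ and $e=(e_i)$. We apply
\S\ref{s:van} after extending scalars to $\kappa$. The colours will be the
geometric constituents of $\nu_*\bar\QQ_\ell$, taken with both signs. We fix an
isomorphism $\bar\QQ_\ell\cong\mathbb C$. Implied constants may depend on all
the data, but not on the parameter $n$ introduced below.

We may suppose that $x_v\in k^2$. Choose $c_v\geq\max(2,c_0)$ so that the
reciprocity maps kill $1+\m_v^{c_v}\bar\OO_v$. For $v\in S$ take
$$
\E_v=e(x_v)R_v,\qquad \V_v=\OO_vx_v+\m_v^{l}\OO_v^2,
$$
with $l$ so large that $e(\m_v^l\OO_v^2)\subset e(x_v)\m_v^{c_v}\bar\OO_v$, and
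that the elements of $\OO_v^*x_v+\m_v^l\OO_v^2$ give the desired approximation
in $\PP^1(k_v)$. Multiply both lattices by $T^n$ at the poles of $T$, where $n$
tends to infinity through multiples of the order of $\Gamma=\prod\Gamma_i$.
This defines a box with
$$
M=O(1),\qquad W=\gamma n+O(1),\qquad \dim V=2\gamma n+O(1).
$$
For $x\in V^\circ$ let $\fe_i(x)$ be the divisor of $e_i(x)$ outside $S$. Its
degree over $\FF_q$ is $N_i=[K_i:k]\gamma n+O(1)$.

For an Artin representation $\rho$ of $K_i$ unramified outside $S$, put
$\Lambda_\rho(\fp^m)=\deg\fp\cdot\operatorname{Tr}\rho(\Frob_\fp^m)$, and let
$\Lambda_\rho$ vanish on the other effective divisors. Let $\Lambda_i$ be this
function for the permutation representation of $L_i/K_i$. Then
$\Lambda_i\geq0$, and $\Lambda_i(\fp)>0$ exactly when $\fp$ lies below a prime
of residual degree one. We shall show that
\begin{equation}\label{eq:asymp}
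\Sigma(n)=\sum_{x\in V^\circ(\FF_q)}\prod_{i=1}^s\Lambda_i(\fe_i(x))
=(\mathfrak c+o(1))\,q^{\dim V}
\end{equation}
for some $\mathfrak c>0$, and that higher prime powers contribute
$o(q^{\dim V})$. This will prove the theorem.

Let $\sigma_\rho$ and $\mu_\rho$ be the coefficients of the Euler product of
$\rho$ and of its inverse. Logarithmic differentiation gives
\begin{equation}\label{eq:Lambda}
\Lambda_\rho(\fe)=-\sum_jj\sum_{\substack{\fa+\fb=\fe\\ \deg\fa=j}}
\mu_\rho(\fa)\sigma_\rho(\fb).
\end{equation}
Up to the sign $(-1)^j$, the inner sum is the trace function of the sheaf
constructed as in \S\ref{s:van} from $(\rho,-)$ with multiplicity $j$ and
$(\rho,+)$ with multiplicity $\deg\fe-j$. Given irreducible constituents
$\boldsymbol\rho=(\rho_i)$ of the permutation representations, and
$\mathbf j=(j_i)$, let $K_{\boldsymbol\rho,\mathbf j}$ be the tensor product of
these sheaves pulled back to $V^\circ$. It is pointwise pure of weight $0$.

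\begin{lemma}\label{l:betti}
There is $A=A(\Delta)$ such that the sum of the compactly supported geometric
Betti numbers of $(V^\circ,K_{\boldsymbol\rho,\mathbf j})$ is $O(A^n)$. The
same bound holds for the variety of triples $(x,\fa,\fb)$ with $x\in V^\circ$,
$2\fa+\fb=\fe_i(x)$ and $\deg\fa$ fixed.
\end{lemma}

\begin{proof}
We use the theorem of Wan and Zhang \cite[\S1.1]{WZ} that a subvariety of
$\mathbb A^a_\kappa$ cut out by equations of degree at most $b$ has total
compactly supported Betti number less than $3(24b+12)^a$.

Let $\fe=\sum\fe_i$, and let $Y$ be the variety of $(x,\fa,\fb)$ with
$x\in V^\circ$, where $\fa$ and $\fb$ are effective divisors on $U'$, $\fa$ is
reduced of degree $j=\sum j_i$, and $\nu_*(\fa+\fb)=\fe(x)$. Since $\rho_i$ is
a summand of $\nu_*\bar\QQ_\ell$, the sheaf $K_{\boldsymbol\rho,\mathbf j}$ is
a summand of the direct image from $Y$ of the sign character of the points of
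$\fa$. Let $Y_1\to Y$ be the torus of units modulo $\fa$. The $j$th compactly
supported direct image of the constant sheaf on $Y_1$ is this sign character.
Raising to a power $h>1$ prime to $p$ acts on the $i$th direct image by
$h^{i-j}$, so the Leray spectral sequence degenerates. It therefore suffices to
bound the Betti numbers of $Y_1$.

Let $\OO$ and $\OO'$ be the integral closures of $\kappa[T]$ in the function
rings of $D_\kappa$ and $D'_\kappa$, and fix bases for them over $\kappa[T]$.
The \emph{size} of an element is the largest degree of its coordinates. For a
fixed fractional ideal $I$ of $\OO$, the divisor $\fe(x)$ corresponds to the
ideal $e(x)I$. After clearing a fixed denominator, $e(x)$ has size $n+O(1)$. We
view $\fa$ and $\fb$ as ideals of $\OO'$ of colength at most $\Delta n+O(1)$.
They have unique Hermite bases $(h_a)$ and $(h'_b)$ over $\kappa[T]$, whose
sizes are at most the colengths. Fixing the degrees of the diagonal entries
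gives a stratification with $n^{O(1)}$ strata. On each we use the coefficients
of the bases as coordinates, and we take as coordinates modulo $\fa$ the $j$
coefficients of a vector reduced with respect to $(h_a)$.

A condition $z\in\fa$ is expressed by $z=\sum w_ah_a$, and a condition
$z\in e(x)I$ by $z=e(x)w$ with $w\in I$. The new unknowns are uniquely
determined, so adjoining them does not change the variety. In this way we
express that $\fa$ and $\fb$ are ideals, and that $\varphi\varphi'\equiv1$
modulo $\fa$. The norm of $\fa\fb$ is generated by the coefficients of the norm
of $\sum\xi_{ab}h_ah'_b$, the $\xi_{ab}$ being indeterminates. As the
colengths agree, $\nu_*(\fa+\fb)=\fe(x)$ says that these coefficients lie in
$e(x)I$. The open condition $x\in V^\circ$ requires $O(1)$ more unknowns.
Finally, since $S\supset S_0$, a polynomial multiple $\partial$ of $d/dT$ is a
derivation of $\OO'$ with no zero on $U'$. The divisor $\fa$ is reduced if and
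only if $\sum\beta_a\partial h_a\equiv1$ is soluble modulo $\fa$. The solutions
$(\beta_a)$ form an affine bundle, which does not change the total Betti
number.

The number of these conditions is bounded in terms of $\Delta$. By Cramer's
rule every unknown has size at most $A_1(\Delta)n+O(1)$. Hence each stratum is
described by equations of degree at most $2\Delta$ in at most
$A_2(\Delta)n+O(1)$ variables, and the first assertion follows. The second is
proved in the same way, using ideals of $\OO$ and the condition
$\fa^2\fb\subset e(x)I$ on the $i$th factor.
\end{proof}

Put $y=n/(2\Delta)$. Decompose each $\Lambda_i$ into irreducible constituents
and insert \eqref{eq:Lambda}. We first bound the terms in which some $\rho_i$
has rank at least $2$, or some $j_i$ exceeds $y$.

The Galois group of $\kappa/\FF_q$ is procyclic. By Clifford theory, the
geometric constituents of $\rho_i$ on the components of $U_\kappa$ are
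therefore pairwise non-isomorphic, and Frobenius permutes them transitively.
Geometrically $K_{\boldsymbol\rho,\mathbf j}$ is a direct sum of sheaves $K_\n$
which are permuted by Frobenius. Only the stable summands contribute to the
trace on cohomology. In a stable pattern all colours of sign $+$ coming from
$\rho_i$ have the same multiplicity. If $\rho_i$ has rank at least $2$, then
each component carries either no such colour of rank one or at least two, and
so $J(\n)\geq N_i/2$. In every case $J(\n)\geq j_i$. Thus the terms under
consideration have $\Theta\geq y-O(1)$. By Theorem \ref{t:van}, Lemma
\ref{l:betti} and Deligne's bound on weights \cite[3.3.1]{Del}, their total is
\begin{equation}\label{eq:err}
O\big(n^{O(1)}A^nq^{\dim V-\delta n/(4\Delta)}\big).
\end{equation}
Since $d\leq\Delta$, we can choose $q_0(\Delta)\geq\Delta$ so that this is
$o(q^{\dim V})$.

The constituents of rank one are the characters $\chi$ of $\Gamma_i$, each
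occurring once, and $\mu_\chi(\fa)\sigma_\chi(\fb)=\mu(\fa)\chi(\fa+\fb)$. On
summing over these characters, the remaining terms become
$$
|\Gamma|\sum_x\prod_{i=1}^s\Big(-\sum_{\substack{\fa_i\leq\fe_i(x)\\
\deg\fa_i\leq y}}\mu(\fa_i)\deg\fa_i\Big),
$$
where $x\in V^\circ(\FF_q)$ is restricted by the condition that each $\fe_i(x)$
have trivial Artin symbol in $\Gamma_i$. By global reciprocity this restriction
depends only on the image of $x$ in $\bigoplus_{v\in S}\V_v/\m_v^{c_v}\V_v$. It
holds on a proportion $\omega$ of that group which is independent of $n$, and
$\omega>0$ by \eqref{eq:rec}. The conditions $\fa_i\leq\fe_i(x)$ are
congruences modulo a divisor of degree at most $sy\leq n/2$ supported outside
$S$. Since $W\geq n-O(1)$, the expression is exactly
$$
|\Gamma|\,\omega\,q^{\dim V}\sum_{\deg\fa_i\leq y}\varrho(\fa_1,\ldots,\fa_s)
\prod_i\big(-\mu(\fa_i)\deg\fa_i\big),
$$
where $\varrho$ is the density of the $x\in\OO_S^2$ satisfying these
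congruences. We must show that the last sum has a positive limit.

Put $\Phi(z)=\sum\varrho(\fa_1,\ldots,\fa_s)\prod_i\mu(\fa_i)z_i^{\deg\fa_i}$.
This is a product of factors $\Phi_v$ over $v\notin S$. Let $Q=q^{\deg v}$. A
single prime of degree one over $v$ imposes a condition of density $1/Q$. Any
other non-empty set of primes above $v$ forces $x\equiv0$, of density $1/Q^2$.
Writing $i(w)$ for the index of the field to which $w$ belongs, we deduce that
$$
\Phi_v(z)\prod_{w\mid v}\big(1-(z_{i(w)}/q)^{\deg w}\big)^{-1}=1+O(Q^{-3/2})
\qquad\text{for }|z_i|\leq q^{1/(4d)}.
$$
Hence $\Phi(z)=H(z)\prod_iZ_i(z_i/q)^{-1}$, where $Z_i$ is the zeta function of
$K_i$ with the factors above $S$ removed, and $H$ is an absolutely convergent
product in this polydisc. By Weil's theorem $\Phi$ is holomorphic there. Each
$Z_i(z/q)^{-1}$ has a simple zero at $z=1$ and is positive for $0<z<1$. Our sum
therefore tends to
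$$
\prod_i\Big(-\frac{\partial}{\partial z_i}\Big)\Phi\,\Big|_{z=(1,\ldots,1)}
=H(1,\ldots,1)\prod_i\Big(-\frac d{dz}Z_i(z/q)^{-1}\Big|_{z=1}\Big).
$$
If $n_v\leq d$ is the number of primes of degree one over $v$, then
$\Phi_v(1,\ldots,1)=(Q-1)(Q+1-n_v)/Q^2$. This is positive because $q\geq d$. So
the limit is positive, and \eqref{eq:asymp} follows.

Finally, if $\fe_i(x)$ is a higher prime power, then $\fe_i(x)=2\fa+\fb$ with
$\deg\fa\geq N_i/3$. The variety of such triples is finite over $V^\circ$, and
on its image $m(x)\geq n/2$ for large $n$. By Lemma \ref{l:codim} it has
dimension at most $\dim V-n/(4d)$. By Lemma \ref{l:betti}, the contribution of
these $x$ is also bounded by \eqref{eq:err}. This completes the proof of
Theorem \ref{t:primes}. \qed

\section{The fibration method}\label{s:fib}

\begin{proof}[Proof of Theorem \ref{t:fib}]
Enlarge $S$ so that it contains $S_0$ and so that $f$ extends to a smooth
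morphism $\mathscr X\to\PP^1_{\OO_S}$, with the following properties. The
closures of the $m_i$ are disjoint and \'etale over $\OO_S$, and $B$ extends to
the part of $\mathscr X$ above their complement. The components of the
$X_{m_i}$ and their residue covers have good reduction. For $v\notin S$, the
fibres over the $\FF_v$-points of this complement have $\FF_v$-points, as does
any geometrically irreducible component over $\FF_v$ of a reduction of $Y_i'$.
The last property holds for large $S$ by the Lang--Weil estimates.

Let $v\notin S$ and $P\in\mathscr X(\OO_v)$, and let $\beta\in B$. If $f(P)$
meets none of the closures of the $m_i$, then $\beta(P)=0$. Suppose instead
that it meets the closure of $m_i$ transversally, so that $P$ reduces to a
point $\bar P$ on a component $Y$ of $X_{m_i}$. Since $\beta$ has order prime
to $p$, the compatibility of residues with pull-back gives
\begin{equation}\label{eq:res}
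\inv_v\beta(P)=(\partial_Y\beta)(\Frob_{\bar P}),
\end{equation}
as in \cite[\S2.4]{Har}.

Let $\mathscr B$ be the product of $B$ and the character groups of the
$\Gamma_i$. A \emph{local datum} at $v$ is a pair $(P,x)$, where
$P\in f^{-1}(U)(k_v)$ and $x\in k_v^2$ represents $f(P)$. It defines a
character of $\mathscr B$ by
$$
\phi_v(P,x)(\beta,\chi)=\inv_v\beta(P)+\sum_i\sum_{w\mid v}
\chi_i(\rec_w(e_i(x))).
$$
Let $\Omega$ be the group generated by those characters which arise from local
data at infinitely many places. We claim that if $(\beta,\chi)$ is killed by
$\Omega$, then
$$
\alpha=\beta+\sum_i\Cores_{K_i/k}(\chi_i,t-\theta_i)
$$
belongs to $\Br(X)$, and $\phi_v(P,x)(\beta,\chi)=\inv_v\alpha(P)$ for all
local data.

Indeed, for almost all $v$ every $\phi_v(P,x)$ kills $(\beta,\chi)$.
Multiplying $x$ by a uniformiser, we find that $\sum_i\Cores\chi_i$ kills
almost all Frobenius elements. It is therefore zero. This gives the formula for
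$\inv_v\alpha(P)$, and shows that $\alpha$ is unramified above $\infty$. Next
let $Y$ be a component of $X_{m_i}$, with integral model $\mathscr Y$, and put
$\psi=\partial_Y\beta+\chi_i\in H^1(Y,\QQ/\ZZ)$. As $f$ is smooth, every
$\FF_v$-point of $\mathscr Y$ is the reduction of a point $P$ as in
\eqref{eq:res}. Taking $x$ primitive, we see that $\psi$ kills the Frobenius
elements of all such points, for almost all $v$. These points have Dirichlet
density one among the closed points of $\mathscr Y$, so $\psi=0$ by
Chebotarev's theorem \cite{Serre}. Over the henselisation of $X$ at the generic
point of $Y$, the class $\alpha$ differs from $(\psi,t-\theta_i)$ by an
unramified class. Hence $\alpha$ is unramified in codimension one, and the
claim follows from purity for the Brauer group \cite{Ces}.

We have obtained finitely many classes $\alpha\in\Br(X)$, and these are the
only classes for which we use the hypothesis on $(P_v)$. Enlarge $S$ so that
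they vanish at $P_v$ for $v\notin S$. For $v\in S$ move $P_v$ slightly into
$f^{-1}(U)$, and choose $x_v$ representing $f(P_v)$. By the claim,
$\sum_{v\in S}\phi_v(P_v,x_v)$ kills the annihilator of $\Omega$, and so lies
in $\Omega$. We may therefore adjoin finitely many places to $S$, with suitable
local data, so that
$$
\sum_{v\in S}\phi_v(P_v,x_v)=0.
$$
This equation says that \eqref{eq:rec} holds and that
$\sum_{v\in S}\inv_v\beta(P_v)=0$ for all $\beta\in B$.

Let $x$ be given by Theorem \ref{t:primes}, and let $t\in U(k)$ be its image.
By the implicit function theorem, for $v\in S$ the fibre $X_t$ has a point
close to $P_v$, at which $B$ takes the same values. It remains to find, for
each $v\notin S$, an integral point of $X_t$ at which $B$ vanishes. If $t$
meets no $m_i$ modulo $v$, this follows from Hensel's lemma. Otherwise $t$
meets some $m_i$ at a prime $w$ of degree one over $v$. As $e_i(x)$ generates a
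prime ideal, $x$ is primitive at $v$, that ideal is $w$, and the intersection
is transversal. Since $L_i$ has a prime of residual degree one above $w$, the
reduction of $Y_i'$ at $w$ has a geometrically irreducible component over
$\FF_v$, and hence an $\FF_v$-point. The residues of $B$ split at its image
$\bar P$ in the reduction of $Y_i$. By Hensel's lemma $\bar P$ lifts to an
integral point of $X_t$, and $B$ vanishes there by \eqref{eq:res}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:proj}]
After a change of coordinate we may assume that the fibre at $\infty$ is
geometrically integral. Let $X^\circ$ be the smooth locus of $f$. It surjects
onto $\PP^1_k$ and its complement has codimension at least $2$, so
$\Br(X^\circ)=\Br(X)$ by purity. The finitely many classes $\alpha$ of the
previous proof vanish on $X(k_v)$ for almost all $v$. Hence a point of
$X(\A)^{\Br}$ can be approximated at any finite set of places by an adelic
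point of $X^\circ$ orthogonal to these classes. We may also arrange that one of
the components being approximated avoids the finitely many exceptional fibres.
The previous proof, with $B=0$, now gives a fibre $X_t$ which satisfies the
Hasse principle and weak approximation, and which has an adelic point close to
the given one. A suitable point of $X_t(k)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:conic}]
Since $X$ is smooth and $p$ is odd, the discriminant of the conic bundle has
simple zeros over $\bar k$. So the degenerate fibres lie over separable points,
and geometrically each is a pair of distinct lines. Thus $[L_i:K_i]\leq2$.
Adding at most two rational points to make $d\geq2$, we have
$\Delta\leq(2r+2)\gamma$. Smooth conics satisfy the Hasse principle and weak
approximation. Hence Theorem \ref{t:proj} applies, with $q_1(r,\gamma)$ the
largest of the numbers $q_0(\Delta)$ for $\Delta\leq(2r+2)\gamma$.
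\end{proof}

\end{document}
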